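\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{cite}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathsf M}
\newcommand{\Cv}{\mathsf C}
\newcommand{\ee}{\mathsf e}
\newcommand{\ii}{\mathrm i}
\newcommand{\hn}{\widehat\nabla}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\spt}{spt}

\title[Minimizers without regular boundary points]{Polyconvex minimizers without regular boundary points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49N60, 35J57, 49Q20}
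\keywords{Boundary regularity, quasiconvexity, manifold constrained problems, Plateau problem}

\begin{document}

\begin{abstract}
We show that minimizers of smooth, uniformly polyconvex integrals with polynomial Dirichlet data can be singular at every boundary point. With smooth data, the same occurs for manifold constrained problems with $p(x)$-growth and for the Plateau problem with an elliptic integrand.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}
This paper concerns the boundary behaviour of solutions to the Dirichlet problem
\begin{equation}\label{dp}
g+W^{1,2}_0(\Omega,\R^N)\ni v\mapsto\min\int_\Omega F(Dv)\dd x,
\end{equation}
where $F$ is strongly quasiconvex with quadratic growth and all the data are smooth. Minimizers are smooth on an open subset of $\Omega$ of full measure. The basic question left open by the corresponding boundary theory is whether they must have at least one regular point on $\partial\Omega$. We show that the answer is negative, in every dimension $n\ge2$ and already for polyconvex integrands.

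\begin{theorem}\label{t1}
For every $n\ge2$ there are an integer $N\equiv N(n)$ and a quadratic polynomial $g\colon\R^n\to\R^N$ with the following property. Given any $\Omega$ as in \eqref{bdd}, there is an integrand $F$ satisfying \eqref{F} such that:
\begin{itemize}
\item[\emph{i.}] problem \eqref{dp} has a solution which is smooth in $\Omega$;
\item[\emph{ii.}] every solution of \eqref{dp} is Lipschitz continuous in $\bar\Omega$;
\item[\emph{iii.}] no solution of \eqref{dp} has a regular boundary point. In particular, no solution is differentiable at any point of $\partial\Omega$.
\end{itemize}
\end{theorem}

Analyticity does not restore regularity, even in the model case of a flat boundary and a vanishing datum.

\begin{theorem}\label{t2}
For every $n\ge2$ there are an integer $N$, a real analytic integrand $F$ satisfying \eqref{F} and a Lipschitz map $u\colon\{x_n\ge0\}\to\R^N$ such that $u$ is real analytic in $\{x_n>0\}$, vanishes on $\{x_n=0\}$, minimizes $\int F(Dv)\dd x$ on every half ball with respect to its own boundary values, and has no regular point on $\{x_n=0\}$.
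\end{theorem}

Theorem \ref{t1} carries over to manifold constrained problems with a variable exponent.

\begin{corollary}\label{cor}
Let $\Omega$ be as in \eqref{bdd}, let $p\in C^\infty(\bar\Omega)$ satisfy $p(\cdot)\ge2$, and let $\mathcal M\subset\R^L$ be a smooth compact submanifold of dimension at least $N(n)$. There are $\tilde g\in C^\infty(\bar\Omega,\mathcal M)$, constants $\lambda,\Lambda>0$ and a smooth function $\tilde F\colon\bar\Omega\times\R^L\times\R^{L\times n}\to[0,\infty)$ with
\begin{equation}\label{px}
\begin{cases}
\ \zeta\mapsto\tilde F(x,v,\zeta)-\lambda(1+|\zeta|^2)^{p(x)/2}\ \mbox{ is polyconvex}\\
\ \tilde F(x,v,\zeta)+(1+|\zeta|^2)|\partial^2_\zeta\tilde F(x,v,\zeta)|\le\Lambda(1+|\zeta|^2)^{p(x)/2},
\end{cases}
\end{equation}
such that $\int_\Omega\tilde F(x,v,Dv)\dd x$ attains its minimum among the maps in $W^{1,p(\cdot)}(\Omega,\mathcal M)$ with trace $\tilde g$, and every minimizer is a Lipschitz map without regular boundary points.
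\end{corollary}

It also has a parametric counterpart.

\begin{theorem}\label{t3}
Let $\Omega$, $N$, $g$ be as in Theorem \ref{t1}, and let $\Gamma\subset\R^{n+N}$ be the graph of $g$ over $\partial\Omega$, with the boundary orientation. There is a smooth, even, translation invariant elliptic integrand $\Phi$ of degree $n$ in $\R^{n+N}$ which attains its minimum among compactly supported integral currents with boundary $\Gamma$, and no minimizing current has a regular boundary point.
\end{theorem}

Assumptions and terminology are collected in Section \ref{ma}. When $\Omega$ is the unit disc, $\Gamma$ is simply the curve $\theta\mapsto(e^{\ii\theta},e^{2\ii\theta}/2,0)$, which lies on a round sphere. The integer $N(n)$ comes from a compactness argument and is not explicit, so the question remains open for small $N\ge2$. We also stress that the singularities found here are singularities of the gradient, while the maps themselves are Lipschitz.

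We now compare these statements with what is known. Full boundary regularity, in the sense of H\"older continuity near $\partial\Omega$, holds for energies of special form. It is due to Jost and Meier \cite{jm} for certain quadratic functionals, to Schoen and Uhlenbeck \cite{su} for harmonic maps, and to Hardt and Lin \cite{hl} and Fuchs \cite{fu} for $p$-harmonic maps; see also \cite{dgk}. Chlebicka, De Filippis and Koch \cite{cdk}, whose work is our starting point, obtained partial and full boundary regularity for manifold constrained $p(x)$-harmonic maps, and the Oseen--Frank energy has recently been treated in \cite{dfww}. For general systems, a boundary singularity was found by Giaquinta \cite{gia}, so only partial results can be expected.

For quasiconvex integrals, interior partial regularity goes back to Evans \cite{ev} and Acerbi and Fusco \cite{af}. The constrained case is in \cite{ho}, and we refer to \cite{km1,dkms} for the size of interior singular sets. At the boundary, regularity criteria in terms of a small excess are available for systems \cite{gr} and for quasiconvex integrals \cite{kr,be}. Since $\partial\Omega$ is negligible, such criteria do not by themselves produce any regular point. Almost everywhere boundary regularity was proved by Duzaar, Kristensen and Mingione \cite{dkm} for monotone systems and by Kristensen and Mingione \cite{km2} for strongly convex integrals, with sufficiently regular coefficients. In particular, if $F$ in \eqref{dp} is uniformly convex, then $\mathcal H^{n-1}$-almost every boundary point is regular. These proofs rest on difference quotients, which are not available under quasiconvexity. In that case, to our knowledge, the existence of a single regular boundary point was undecided. The nowhere $C^1$ maps of M\"uller and \v Sver\'ak \cite{ms}, Sz\'ekelyhidi \cite{sz} and Kristensen and Taheri \cite{kt} are critical points or weak local minimizers, and by Evans' theorem they cannot be minimizers.

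For the area functional, every boundary point is regular in codimension one \cite{hs}, and in any codimension if $\Gamma$ lies on the boundary of a uniformly convex set \cite{all}. In general, regular boundary points are dense, by the theorem of De Lellis, De Philippis, Hirsch and Massaccesi \cite{ddhm}. For the elliptic integrands of Almgren \cite{alm} one has the small excess theorems of \cite{har,ds}. Theorem \ref{t3} shows that neither the result of \cite{all} nor that of \cite{ddhm} extends to this class.

Our minimizers oscillate with amplitude and wavelength comparable to the distance from the boundary. The closest earlier construction is that of Iwaniec, Verchota and Vogel \cite{ivv}, who used such a refinement to show that the polyconvex hulls of the gradients on the two sides of an interface need not be rank-one connected. Here the integrand has to be smooth and uniformly polyconvex, which requires much more: the set of gradients must have a trivial hull, in a quantitative sense. We achieve this by reading the oscillation off the weak unstable foliation of an Anosov flow. The key fact is that this foliation carries no invariant transverse measure, an idea that belongs to the theory of Plante \cite{pl} and Sullivan \cite{sul}. The use of minors to force a measure to be a Dirac mass is classical, see \cite{sv}, and so is the construction of quasiconvex functions by relaxing a distance, see \cite{zh}. We prove all the versions that we need.

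\subsubsection*{Organization of the paper} Section \ref{pre} fixes the setting and shows how to build an integrand with a prescribed zero set. The oscillating profile is constructed in Section \ref{casc}. Section \ref{fail} contains the proofs of Theorems \ref{t1}--\ref{t2} and of Corollary \ref{cor}, and Section \ref{plat} that of Theorem \ref{t3}.

\section{Preliminaries}\label{pre}
\subsection{Notation}
The letter $c$ stands for a positive constant that may change between occurrences. All norms are Euclidean. For $\xi\in\R^{N\times n}$ we set
$$
\M(\xi):=(e_1,\xi e_1)\wedge\dots\wedge(e_n,\xi e_n)\in\textstyle\bigwedge_n\R^{n+N}.
$$
Up to signs, the coordinates of $\M(\xi)$ are $1$ and all the minors of $\xi$. The vector of the $2\times2$ minors is denoted by $\M_2(\xi)$. A function on $\R^{N\times n}$ is \emph{polyconvex} if it is a convex function of $\M(\xi)$.

A \emph{discrete probability} is a probability measure with finite support. For a discrete probability $\nu$ on $\R^{N\times n}$ we write
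$$
\bar\nu:=\int\xi\dd\nu,\qquad\Var(\nu):=\int|\xi-\bar\nu|^2\dd\nu,\qquad\Cv(\nu):=\int\M_2(\xi-\bar\nu)\dd\nu .
$$
Since $\M_2$ is quadratic,
\begin{equation}\label{cov}
\Cv(\nu)=\int\M_2\dd\nu-\M_2(\bar\nu)=\frac12\iint\M_2(\xi-\tilde\xi)\dd\nu(\xi)\dd\nu(\tilde\xi).
\end{equation}
We denote by $\mathcal P$ the class of discrete probabilities with $\int\M\dd\nu=\M(\bar\nu)$. This class is invariant under translations, and $\Cv(\nu)=0$ for $\nu\in\mathcal P$.

Finally, we fix a smooth, even, convex function $\varpi$ on $\R$ with $\varpi(r)=|r|$ for $|r|\ge1$. Then $\varpi(r)\ge|r|$ and $|\varpi'|\le1$.

\subsection{Main assumptions}\label{ma}
Throughout, $n\ge2$ and
\begin{equation}\label{bdd}
\Omega\subset\R^n\ \mbox{ is open and bounded, and }\ \partial\Omega\ \mbox{ is }C^\infty\mbox{-regular}.
\end{equation}
Our integrands satisfy, for some $0<\lambda\le\Lambda<\infty$,
\begin{equation}\label{F}
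\begin{cases}
\ F\in C^\infty(\R^{N\times n}),\quad F\ge0,\quad|D^2F|\le\Lambda\\
\ \xi\mapsto F(\xi)-\lambda|\xi|^2\ \mbox{ is polyconvex}.
\end{cases}
\end{equation}
In particular they are strongly quasiconvex: for every $\xi$ and every $\varphi\in C_c^\infty(\R^n,\R^N)$,
$$
\int\left[F(\xi+D\varphi)-F(\xi)\right]\dd x\ge\lambda\int|D\varphi|^2\dd x .
$$
Since our results are negative, we adopt very weak notions of regular point.

\begin{definition}\label{dreg}
A point $x_0\in\partial\Omega$ is regular for a Lipschitz map $v\colon\bar\Omega\to\R^N$ if there is $\xi\in\R^{N\times n}$ such that
\begin{equation}\label{flat}
\liminf_{r\to0}\ \frac1r\sup_{x\in\bar\Omega\cap B_r(x_0)}|v(x)-v(x_0)-\xi(x-x_0)|=0 .
\end{equation}
\end{definition}

This holds if $v$ is differentiable at $x_0$. It therefore holds at regular points in the customary sense, near which $Dv$ is continuous up to the boundary. We use the same definition on a half space.

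\begin{definition}\label{dell}
A translation invariant integrand of degree $n$ in $\R^{n+N}$ is a positive, positively $1$-homogeneous function $\Phi$ on the nonzero simple $n$-vectors. For an integral current $T$ we set $\Phi(T):=\int\Phi(\vec T)\dd\|T\|$. The integrand is elliptic if there is $\lambda>0$ such that
$$
\Phi(T)-\Phi(D)\ge\lambda\left(\|T\|(\R^{n+N})-\|D\|(\R^{n+N})\right)
$$
whenever $D$ is an oriented flat $n$-disc and $T$ is a compactly supported integral current with $\partial T=\partial D$. A point of $\spt\partial T$ is regular for $T$ if, in a neighborhood of it, $\spt T$ is contained in an $n$-dimensional $C^1$ submanifold, with or without boundary.
\end{definition}

For currents and ellipticity we refer to \cite{alm,fed}.

\subsection{Well-known results}
The first lemma can be found in \cite[Theorem 5.6 and Chapter 8]{dac}.

\begin{lemma}\label{pc}
A function $H\colon\R^{N\times n}\to\R$ which is bounded from below is polyconvex if and only if $H(\bar\nu)\le\int H\dd\nu$ for all $\nu\in\mathcal P$. In this case:
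\begin{itemize}
\item[\emph{i.}] $H$ is continuous, and $\int H(Dv)\dd x$ is sequentially weakly$^*$ lower semicontinuous in $W^{1,\infty}$ on balls;
\item[\emph{ii.}] $H$ is a finite convex function of $\M$. Hence for every $\xi_0$ there is a linear form $\ell$ with $H\ge\ell\circ\M$ and equality at $\xi_0$, and $|\ell|$ is bounded locally uniformly in $\xi_0$.
\end{itemize}
\end{lemma}

The next two facts are due to Cartan \cite{car} and Whitney \cite{wh} respectively. They are needed only for Theorem \ref{t2}.

\begin{lemma}\label{an}
\emph{i.} Every compact real analytic submanifold $Z\subset\R^k$ without boundary is the common zero set of finitely many real analytic functions on $\R^k$ whose gradients span the normal space of $Z$ at each of its points.

\emph{ii.} If $\alpha\in C^\infty(\R^k)$ and $\omega$ is continuous and positive on $\R^k$, there is a real analytic $\tilde\alpha$ with $|D^j(\tilde\alpha-\alpha)|\le\omega$ for $j=0,1,2$.
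\end{lemma}

\subsection{Rigid sets}
\begin{definition}
A nonempty closed set $\mathcal K\subset\R^{N\times n}$ is $c_0$-rigid if $\Var(\nu)\le c_0|\Cv(\nu)|$ for every discrete probability $\nu$ supported in $\mathcal K$.
\end{definition}

A single point is rigid. For a second example, let $N_1:=n(n-1)$, identify $\mathbb C$ with $\R^2$, and define $q\colon\R^n\to\R^{N_1}$ by
$$
q(x):=\left(\tfrac12(x_j+\ii x_k)^2\right)_{j<k},\qquad\mbox{so that}\qquad Dq(x)b=\big((x_j+\ii x_k)(b_j+\ii b_k)\big)_{j<k}.
$$
The map $x\mapsto Dq(x)$ is linear, and
\begin{equation}\label{qinj}
x\mapsto Dq(x)b\ \mbox{ is injective for every }b\in\R^n\setminus\{0\}.
\end{equation}
The minor of $Dq(x)$ formed by the two rows labelled $(j,k)$ and the columns $j,k$ equals $x_j^2+x_k^2$. These minors add up to $|Dq(x)|^2/2$. Hence
\begin{equation}\label{qrig}
\mbox{the linear subspace }Dq(\R^n)\subset\R^{N_1\times n}\mbox{ is rigid}.
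\end{equation}

\begin{lemma}\label{stab}
If $\mathcal K$ is $c_0$-rigid and $\nu$ is a discrete probability on $\R^{N\times n}$ with $\Cv(\nu)=0$, then
$$
\Var(\nu)\le c(n,N,c_0)\int\dist^2(\xi,\mathcal K)\dd\nu .
$$
\end{lemma}
\begin{proof}
For $\xi\in\spt\nu$ let $\pi(\xi)$ be a nearest point in $\mathcal K$. Put $\nu':=\pi_\#\nu$ and $E:=\int|\xi-\pi(\xi)|^2\dd\nu$. The functions $\xi-\bar\nu$ and $\pi(\xi)-\bar\nu'$ differ by at most $\sqrt E$ in $L^2(\nu)$. As $\M_2$ is quadratic and $\Cv(\nu)=0$,
$$
\Var(\nu')\le c_0|\Cv(\nu')|\le c\left(E+\sqrt{E\Var(\nu')}\right).
$$
Thus $\Var(\nu')\le cE$, and $\Var(\nu)\le2\Var(\nu')+2E\le cE$.
\end{proof}

An estimate of this type is all that is needed to produce an integrand.

\begin{proposition}\label{env}
Let $\psi\in C^\infty(\R^{N\times n})$ be non-negative and equal to $|\xi|^2$ outside a ball, with $Z:=\{\psi=0\}\ne\emptyset$. Assume that
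\begin{equation}\label{psirig}
\Var(\nu)\le c_1\int\psi\dd\nu\qquad\mbox{for all }\nu\in\mathcal P .
\end{equation}
Then there is $F$ as in \eqref{F} such that $F=0$ on $Z$, $F\ge\eps\psi$ for some $\eps>0$, and $F-\lambda|\cdot|^2$ is bounded from below.
\end{proposition}
\begin{proof}
For $\gamma\in\R$, say that a function $H$ \emph{has gain $\gamma$ at $\xi$} if
$$
\int H\dd\nu\ge H(\xi)+\gamma\Var(\nu)\qquad\mbox{for all }\nu\in\mathcal P\mbox{ with }\bar\nu=\xi .
$$
The function $|\cdot|^2$ has gain $1$ everywhere. The derivatives $D^2\psi$ and $D^3\psi$ are bounded, so by Taylor's formula $\psi$ has gain $-c_2$ everywhere, for some $c_2>0$.

\subsubsection*{Step 1: Near the zero set} Set
$$
R(\xi,\eta):=\psi(\xi+\eta)-\psi(\xi)-D\psi(\xi)\eta=\int_0^1(1-t)D^2\psi(\xi+t\eta)[\eta,\eta]\dd t .
$$
For $\xi_0\in Z$ we have $R(\xi_0,\eta)=\psi(\xi_0+\eta)$ and $|R(\xi,\eta)-R(\xi_0,\eta)|\le c|\xi-\xi_0||\eta|^2$. Let $\nu\in\mathcal P$. Applying \eqref{psirig} to the translate of $\nu$ with barycenter $\xi_0$ gives
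$$
\int\psi\dd\nu-\psi(\bar\nu)=\int R(\bar\nu,\xi-\bar\nu)\dd\nu\ge\left(c_1^{-1}-c|\bar\nu-\xi_0|\right)\Var(\nu).
$$
The sublevel sets of $\psi$ are compact and shrink to $Z$. So there is $\kappa>0$ such that
\begin{equation}\label{near}
\psi\ \mbox{ has gain }(2c_1)^{-1}\mbox{ at every point of }\{\psi\le4\kappa\}.
\end{equation}

\subsubsection*{Step 2: Away from the zero set} Define
$$
H_0(\xi):=\inf\left\{\int\psi\dd\nu\colon\nu\in\mathcal P,\ \bar\nu=\xi\right\}.
$$
If each atom of a measure in $\mathcal P$ is replaced by a measure in $\mathcal P$ having that atom as barycenter, the result is again in $\mathcal P$. Hence $H_0$ has gain $0$ everywhere, and it is continuous by Lemma \ref{pc}. For $\nu\in\mathcal P$,
$$
\psi(\bar\nu)\le\int\psi\dd\nu+c_2\Var(\nu)\le(1+c_1c_2)\int\psi\dd\nu .
$$
Therefore $c_3\psi\le H_0\le\psi$, with $c_3:=(1+c_1c_2)^{-1}$.

Let $\rho_r$ be a standard even mollifier and put $H:=H_0*\rho_r+r|\cdot|^2$. Since $\mathcal P$ is translation invariant, the smooth function $H$ has gain $r$ everywhere. Moreover $\psi*\rho_r\to\psi$ uniformly as $r\to0$. We can thus fix $r>0$ so that
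$$
H\le c_3\kappa\ \mbox{ on }Z,\qquad H\ge3c_3\kappa\ \mbox{ on }\{\psi\ge4\kappa\}.
$$
Take a smooth convex function $\phi$ with $\phi(t)=0$ for $t\le c_3\kappa$ and $\phi(t)=t-2c_3\kappa$ for $t\ge3c_3\kappa$. Then $\phi,\phi'\ge0$, and by convexity $\phi\circ H$ has gain $r\phi'(H(\xi))$ at $\xi$. This gain is non-negative everywhere and equals $r$ on $\{\psi\ge4\kappa\}$. Set
$$
F_1:=\phi\circ H+\eps\psi,\qquad\eps:=r/(2c_2).
$$
By \eqref{near}, $F_1$ has gain $\lambda:=\min\{r/2,\eps/(2c_1)\}$ everywhere. Furthermore $F_1=0$ on $Z$ and $\eps\psi\le F_1\le c(1+|\cdot|^2)$.

\subsubsection*{Step 3: Behaviour at infinity} Let $F_2:=A|\cdot|^2-B$. We choose $A>\lambda$ so that $F_2-F_1\to\infty$ at infinity, and then $B$ so that $F_2\le-1$ on $Z$. Put
$$
F:=\tfrac12\left(F_1+F_2+\varpi(F_1-F_2)\right).
$$
Then $F\ge F_1$, $F=F_1=0$ on $Z$, and $F=F_2$ outside a ball. In particular $D^2F$ is bounded and $F-\lambda|\cdot|^2$ is bounded from below. By the convexity of $\varpi$, for every $\xi_0$ there is $\alpha\in[0,1]$ with
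$$
F-F(\xi_0)\ge\alpha\left(F_1-F_1(\xi_0)\right)+(1-\alpha)\left(F_2-F_2(\xi_0)\right).
$$
So $F$ has gain $\lambda$ everywhere, and $F-\lambda|\cdot|^2$ is polyconvex by Lemma \ref{pc}.
\end{proof}

\section{A rigid oscillating profile}\label{casc}
\subsection{The space of phases}
The symmetric matrix $\mathsf A:=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ has orthonormal eigenvectors $\ee,\ee^\perp$, with eigenvalues $\varrho>1$ and $1/\varrho$. Let $X$ be the quotient of $(\R^2/\mathbb Z^2)^n\times\R$ by the group generated by
$$
(\theta_1,\dots,\theta_n,s)\mapsto(\mathsf A\theta_1,\dots,\mathsf A\theta_n,s+\log\varrho).
$$
It is a compact, connected, real analytic manifold of dimension $2n+1$. The vector fields
$$
S:=\partial_s,\qquad U_j:=e^{s}\,\ee\cdot\partial_{\theta_j},\qquad U_j^-:=e^{-s}\,\ee^\perp\cdot\partial_{\theta_j}\qquad(j=1,\dots,n)
$$
are invariant under the group, so they form an analytic frame on $X$. We give $X$ the metric for which this frame is orthonormal. The eigenfunctions of its Laplacian are analytic, and so analytic functions are dense in $C^2(X)$. For $b\in\R^n$ we write $U_b:=\sum_jb_jU_j$.

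Given $f\in C^\infty(X,\R^k)$, define $G_f\colon\R^n\times X\to\R^{k\times n}$ by
\begin{equation}\label{G}
G_f(a,y)\,b:=U_bf(y)+(a\cdot b)\left(Sf(y)+f(y)\right),\qquad b\in\R^n .
\end{equation}
To see where this comes from, let $d$ be a smooth positive function on an open subset of $\R^n$, and set
\begin{equation}\label{P}
P(x):=\left[x_1\ee,\dots,x_n\ee,\log d(x)\right]\in X .
\end{equation}
Then $d\,\partial_jP=U_j+(\partial_jd)S$ along $P$, and therefore
\begin{equation}\label{Dw}
w:=d\cdot(f\circ P)\qquad\mbox{satisfies}\qquad Dw(x)=G_f(Dd(x),P(x)).
\end{equation}
So $w$ tends to zero with $d$, while $Dw$ stays in a compact set as long as $Dd$ is bounded.

Now fix orthonormal vectors $a,b\in\R^n$. For a scalar function $f$ put
$$
\hn f:=\big(G_f(a,\cdot)b,\ G_f(a,\cdot)a\big)=\big(U_bf,\ (U_a+S)f+f\big)\in\R^2 .
$$We introduce local coordinates on $X$ adapted to $(a,b)$. Let $t:=e^s$ and write
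$$
\theta-t\,(a_1\ee,\dots,a_n\ee)=\sigma\,(b_1\ee,\dots,b_n\ee)+\eta,
$$
where $\sigma\in\R$ and $\eta\in(b_1\ee,\dots,b_n\ee)^\perp\cong\R^{2n-1}$. In the coordinates $(\sigma,t,\eta)$ we have $U_b=t\partial_\sigma$ and $U_a+S=t\partial_t$. Setting $z:=(\sigma,t)$, this means that
\begin{equation}\label{chart}
\hn f=\nabla_z(tf).
\end{equation}

\subsection{Absence of invariant measures}
\begin{lemma}\label{noinv}
Let $y_0\in X$ and let $m$ be a non-negative Radon measure on $X\setminus\{y_0\}$. Assume that each point of $X\setminus\{y_0\}$ has an open neighborhood $O\subset X\setminus\{y_0\}$ such that
$$
\int\det(\hn f,\hn h)\dd m=0\qquad\mbox{for all }f,h\in C_c^\infty(O).
$$
Then $m=0$.
\end{lemma}
\begin{proof}
We may assume that each $O$ lies in a chart. Given $f$, choose $h$ so that $th=t$, respectively $th=\sigma$, near $\spt f$. By \eqref{chart}, $\hn h=(0,1)$, respectively $\hn h=(1,0)$, on $\spt f$. With a partition of unity we obtain
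\begin{equation}\label{inv}
\int\hn f\dd m=0\qquad\mbox{for all }f\in C_c^\infty(X\setminus\{y_0\}).
\end{equation}

We next bound $m$ near $y_0$. Take a chart $\Delta\times Y$ around $y_0=(z_0,\eta_0)$, with $\Delta$ a disc. For $0\le\beta\in C_c^\infty(Y)$, let $m_\beta$ be the image of $\beta(\eta)m$ under the projection onto $\Delta$. By \eqref{chart} and \eqref{inv}, $m_\beta$ is a Radon measure with zero distributional gradient on the connected set $\Delta\setminus\{z_0\}$. So it is a constant multiple of Lebesgue measure there. If $\beta$ vanishes near $\eta_0$, the same holds on all of $\Delta$, which shows that $m$ does not charge $\{z_0\}\times(Y\setminus\{\eta_0\})$. Taking now $\beta=1$ near $\eta_0$, we find
$$
m\left(B_r(y_0)\setminus\{y_0\}\right)\le cr^2\qquad\mbox{for small }r>0 .
$$
In particular $m$ is finite.

Let $\chi_r\in C_c^\infty(B_r(y_0))$ satisfy $0\le\chi_r\le1$, $|D\chi_r|\le c/r$ and $\chi_r=1$ near $y_0$. The second component of \eqref{inv}, with $f=1-\chi_r$, gives
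$$
\int(1-\chi_r)\dd m=\int(U_a+S)\chi_r\dd m\le cr .
$$
We conclude by letting $r\to0$.
\end{proof}

\subsection{Rigidity}
For a probability measure $\mu$ on $X$ we set
$$
V(\mu):=\iint\dist^2(y,\tilde y)\dd\mu(y)\dd\mu(\tilde y).
$$

\begin{proposition}\label{rig}
There are an integer $N_2$, a constant $c$ and a real analytic immersion $f\colon X\to\R^{N_2}$, all depending only on $n$, such that $G:=G_f$ satisfies
\begin{equation}\label{key}
V(\mu)\le c\left|\Cv\big(G(a,\cdot)_\#\mu\big)\right|
\end{equation}
for every $a\in\mathbb S^{n-1}$ and every discrete probability $\mu$ on $X$.
\end{proposition}
\begin{proof}
We argue by contradiction, in four steps.

\subsubsection*{Step 1: A contradicting sequence} Let $\{f_j\}$ be a sequence of analytic functions which is dense in $C^2(X)$. By compactness, $(f_1,\dots,f_k)$ is an immersion for all large $k$. If the proposition fails, then for each such $k$ there are $a_k\in\mathbb S^{n-1}$ and a discrete probability $\mu_k$ with
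\begin{equation}\label{contra}
\left|\Cv\big(G_{(f_1,\dots,f_k)}(a_k,\cdot)_\#\mu_k\big)\right|<V_k/k,\qquad V_k:=V(\mu_k)>0 .
\end{equation}
Choose unit vectors $b_k\perp a_k$. Passing to a subsequence, $(a_k,b_k)\to(a,b)$, and $\mu_k$ converges weakly to a probability measure $\mu$.

Let $\hn$ be the operator associated with $(a,b)$. For $f,h\in C^2(X)$ set
\begin{align}
B_k(f,h)&:=\frac12\iint\det\big(\hn f(y)-\hn f(\tilde y),\,\hn h(y)-\hn h(\tilde y)\big)\dd\mu_k(y)\dd\mu_k(\tilde y)\label{B1}\\
&\phantom{:}=\int\det(\hn f,\hn h)\dd\mu_k-\det\left(\int\hn f\dd\mu_k,\int\hn h\dd\mu_k\right).\label{B2}
\end{align}
Define $B_k'$ in the same way, with $(a_k,b_k)$ in place of $(a,b)$. By \eqref{cov} and the Cauchy--Binet formula, for $j,l\le k$ the number $B_k'(f_j,f_l)$ is a combination, with coefficients of modulus at most $1$, of $n(n-1)/2$ entries of the vector in \eqref{contra}. Thus $|B_k'(f_j,f_l)|\le c(n)V_k/k$. On the other hand, $\hn f$ is affine in $(a,b)$, so \eqref{B1} gives
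\begin{align*}
|B_k(f,h)|&\le c\|f\|_{C^2}\|h\|_{C^2}V_k,\\
|B_k(f,h)-B_k'(f,h)|&\le c\left(|a_k-a|+|b_k-b|\right)\|f\|_{C^2}\|h\|_{C^2}V_k .
\end{align*}
By density it follows that
\begin{equation}\label{Bto0}
B_k(f,h)=o(V_k)\qquad\mbox{for all }f,h\in C^\infty(X).
\end{equation}

\subsubsection*{Step 2: The limit is a Dirac mass} The sequence $V_k$ is bounded, so \eqref{B2} and \eqref{Bto0} yield
$$
J(f,h):=\int\det(\hn f,\hn h)\dd\mu=\det\left(\int\hn f\dd\mu,\int\hn h\dd\mu\right).
$$
The last expression shows that the alternating form $J$ has rank at most two. The first one shows that $J(f,h)=0$ if $f$ and $h$ have disjoint supports.

Call $y\in X$ \emph{active} if for every open neighborhood $O$ of $y$ there are $f,h\in C_c^\infty(O)$ with $J(f,h)\ne0$. Two distinct active points would give two such pairs supported in disjoint sets, and $J$ would have rank four on their span. Hence there is $y_0\in X$ such that no point of $X\setminus\{y_0\}$ is active. Lemma \ref{noinv}, applied to the restriction of $\mu$ to $X\setminus\{y_0\}$, gives $\mu=\delta_{y_0}$. In particular $V_k\to0$.

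\subsubsection*{Step 3: The mass away from $y_0$} Let $K\subset X\setminus\{y_0\}$ be compact, and let $O$ be an open neighborhood of $y_0$ at distance $r>0$ from $K$. Then $V_k\ge r^2\mu_k(O)\mu_k(K)$ and $\mu_k(O)\to1$, so $\mu_k(K)=O(V_k)$. Along a further subsequence, $\mu_k/V_k$ converges weakly$^*$ to a Radon measure $m$ on $X\setminus\{y_0\}$.

For $f,h\in C_c^\infty(X\setminus\{y_0\})$ the last term in \eqref{B2} is $O(V_k^2)$. Dividing \eqref{B2} by $V_k$ and using \eqref{Bto0}, we get $\int\det(\hn f,\hn h)\dd m=0$. By Lemma \ref{noinv}, $m=0$. This means that
\begin{equation}\label{far}
\mu_k(X\setminus O)=o(V_k)\qquad\mbox{for every open neighborhood $O$ of }y_0 .
\end{equation}

\subsubsection*{Step 4: The mass near $y_0$} Take the coordinates $(z,\eta)$ near $y_0$ and regard $z=\sigma+\ii t$ as a complex variable. Choose a small coordinate ball $O\ni y_0$ and real functions $h_l,\tilde h_l\in C^\infty(X)$, $0\le l\le2n-1$, such that on $O$
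$$
t(h_0+\ii\tilde h_0)=z^2/2,\qquad t(h_l+\ii\tilde h_l)=z\eta_l\quad(1\le l\le2n-1).
$$
These functions are holomorphic in $z$, with complex derivatives $z$ and $\eta_l$. So \eqref{chart} gives, for $y=(z,\eta)$ and $\tilde y=(\tilde z,\tilde\eta)$ in $O$,
$$
\sum_l\det\big(\hn h_l(y)-\hn h_l(\tilde y),\,\hn\tilde h_l(y)-\hn\tilde h_l(\tilde y)\big)=|z-\tilde z|^2+|\eta-\tilde\eta|^2 .
$$
The right-hand side is at least $c^{-1}\dist^2(y,\tilde y)$, and the left-hand side is bounded on $X\times X$. By \eqref{B1} and \eqref{far},
$$
\sum_lB_k(h_l,\tilde h_l)\ge c^{-1}V_k-c\,\mu_k(X\setminus O)=\left(c^{-1}-o(1)\right)V_k ,
$$
which contradicts \eqref{Bto0}.
\end{proof}

From now on, $f$ and $G$ are those of Proposition \ref{rig}.

\begin{corollary}\label{Gprop}
There is $c_0\equiv c_0(n)$ such that, for every $a\in\mathbb S^{n-1}$:
\begin{itemize}
\item[\emph{i.}] the set $G(a,X)$ is $c_0$-rigid;
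\item[\emph{ii.}] the map $G(a,\cdot)$ is a real analytic embedding of $X$;
\item[\emph{iii.}] $G(a,y)b\ne0$ for all $y\in X$ and all $b\ne0$ orthogonal to $a$.
\end{itemize}
\end{corollary}
\begin{proof}
The maps $G(a,\cdot)$ are uniformly Lipschitz, so (\emph{i.}) follows from \eqref{key}. Taking $\mu=(\delta_y+\delta_{\tilde y})/2$ in \eqref{key} gives $\dist(y,\tilde y)\le c|G(a,y)-G(a,\tilde y)|$, which proves (\emph{ii.}). Finally, for $b\perp a$ we have $G(a,y)b=U_bf(y)$ by \eqref{G}, and this does not vanish because $f$ is an immersion.
\end{proof}

\section{Failure of boundary regularity}\label{fail}
We first record a condition that a map of zero energy must satisfy at a regular point.

\begin{lemma}\label{nec}
Let $F$ satisfy \eqref{F}, with $Z:=\{F=0\}$. Let $\Omega$ be as in \eqref{bdd} or a half space, and let $g$ be smooth. Let $v$ be a Lipschitz map on $\bar\Omega$ with $Dv\in Z$ almost everywhere and $v=g$ on $\partial\Omega$. If $x_0\in\partial\Omega$ is regular for $v$, then there is $\xi\in Z$ such that
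\begin{equation}\label{match}
\xi b=Dg(x_0)b\qquad\mbox{for all }b\in T_{x_0}\partial\Omega .
\end{equation}
\end{lemma}
\begin{proof}
Let $\xi$ and $r_k\to0$ realize \eqref{flat}. Restricting \eqref{flat} to $\partial\Omega$ gives \eqref{match}. Let $B\subset B_1(0)$ be a ball whose closure lies in the open tangent half space to $\Omega$ at $x_0$. The maps $v_k(x):=r_k^{-1}(v(x_0+r_kx)-v(x_0))$ are equi-Lipschitz on $B$ and converge uniformly to $x\mapsto\xi x$. Since $F(Dv_k)=0$, Lemma \ref{pc} (\emph{i.}) yields $F(\xi)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
Set $N:=N_1+N_2$ and $g:=(q,0)$. We split matrices as $\xi=(\xi',\xi'')\in\R^{N_1\times n}\times\R^{N_2\times n}$. By \eqref{qinj} there is a linear map $\xi\mapsto x(\xi)\in\R^n$, depending only on $\xi'$, such that $x(\xi)=x$ whenever $\xi'=Dq(x)$.

\subsubsection*{Step 1: The map} By truncating the signed distance from $\partial\Omega$ we find $\delta>0$ and a smooth $1$-Lipschitz function $d$ on $\R^n$ such that $\Omega=\{d>0\}$, $\partial\Omega=\{d=0\}$, the set $\{|d|<3\delta\}$ is bounded, and $|Dd|=1$ on it. With $P$ as in \eqref{P}, put
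$$
w:=d\cdot(f\circ P),\qquad u:=(q,w).
$$
The map $u$ is smooth in $\Omega$. By \eqref{Dw} it extends to a Lipschitz map on $\bar\Omega$, with $u=g$ on $\partial\Omega$.

\subsubsection*{Step 2: The zero set} By Corollary \ref{Gprop} (\emph{ii.}),
$$
\mathcal Y:=\left\{(a,G(a,y))\colon a\in\mathbb S^{n-1},\ y\in X\right\}
$$
is a compact smooth submanifold of $\R^n\times\R^{N_2\times n}$. Let $\Psi$ be a smooth function which equals $\dist^2(\cdot,\mathcal Y)$ in a neighborhood of $\mathcal Y$ and is bounded from below by a positive constant elsewhere. Choose smooth non-negative functions $W,\chi_0,\chi_1$ on $\R^n$ such that
\begin{gather*}
\{W=0\}=\bar\Omega,\qquad\spt\chi_0\subset\Omega,\qquad\chi_0=1\ \mbox{ on }\{d\ge\delta\},\\
\spt\chi_1\subset\{|d|<3\delta\},\qquad\chi_1=1\ \mbox{ on }\{|d|\le2\delta\}.
\end{gather*}
Writing $x=x(\xi)$, define the smooth function
$$
\psi_0(\xi):=|\xi'-Dq(x)|^2+W(x)+\chi_0(x)|\xi''-Dw(x)|^2+\chi_1(x)\Psi(Dd(x),\xi''),
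$$
and let $Z:=\{\psi_0=0\}$. At each point of $\bar\Omega$ one of $\chi_0,\chi_1$ equals $1$. Together with \eqref{Dw}, this gives
\begin{equation}\label{Z}
Du(\Omega)\subset Z\subset\left\{\big(Dq(x),G(Dd(x),y)\big)\colon x\in\bar\Omega,\ y\in X\right\}.
\end{equation}
In particular $Z$ is compact. Let $0\le\vartheta\le1$ be a smooth compactly supported function, equal to $1$ on an open ball that contains $Z$ and the origin. We set
$$
\psi:=\vartheta\psi_0+(1-\vartheta)|\cdot|^2 .
$$
Then $\{\psi=0\}=Z$ and $\psi=\psi_0$ near $Z$. Moreover, for each $r_0>0$,
\begin{equation}\label{coerc}
1+|\xi|^2\le c(r_0)\max\{\psi(\xi),r_0\}\qquad\mbox{for all }\xi .
\end{equation}

\subsubsection*{Step 3: Freezing the point} For $x_0\in\R^n$ let
$$
\mathcal K(x_0):=\begin{cases}
\ \{Du(x_0)\}&\mbox{if }d(x_0)>3\delta/2\\
\ \{Dq(x_0)\}\times G(Dd(x_0),X)&\mbox{if }|d(x_0)|\le3\delta/2\\
\ \{0\}&\mbox{if }d(x_0)<-3\delta/2 .
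\end{cases}
$$
These sets are uniformly bounded, and they are $c_0$-rigid by Corollary \ref{Gprop} (\emph{i.}). We claim that
\begin{equation}\label{freeze}
\dist^2(\xi,\mathcal K(x_0))\le cE,\qquad E:=\psi(\xi)+|x(\xi)-x_0|^2,
\end{equation}
with $c$ independent of $\xi$ and $x_0$.

By \eqref{coerc} we may assume that $E$ is smaller than any fixed $r_0>0$. Then $\xi$ is close to $Z$, so $\psi(\xi)=\psi_0(\xi)$, and $x=x(\xi)$ is close both to $\bar\Omega$ and to $x_0$. This rules out the third case. In the other two we have $|\xi'-Dq(x_0)|^2\le cE$.

In the first case the segment from $x$ to $x_0$ lies in the compact set $\{d\ge\delta\}$, where $w$ is smooth and $\chi_0=1$. Thus $|\xi''-Dw(x_0)|^2\le cE$.

In the second case $\chi_1(x)=1$, so $\Psi(Dd(x),\xi'')\le E$. Hence there is $(a,y)\in\mathbb S^{n-1}\times X$ with $|a-Dd(x)|^2+|\xi''-G(a,y)|^2\le E$. Since $G$ is affine in $a$, it follows that $|\xi''-G(Dd(x_0),y)|^2\le cE$. This proves \eqref{freeze}.

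\subsubsection*{Step 4: The integrand} Let $\nu\in\mathcal P$ and let $\nu'$ be its image under $\xi\mapsto\xi'$. Then $\Cv(\nu')=0$. By \eqref{coerc} and the definition of $\psi_0$ we have $|\xi'-Dq(x(\xi))|^2\le c\psi(\xi)$ for all $\xi$. So \eqref{qrig} and Lemma \ref{stab} give, for $x_0:=x(\bar\nu)$,
$$
\int|x(\xi)-x_0|^2\dd\nu\le c\Var(\nu')\le c\int\psi\dd\nu .
$$
We apply Lemma \ref{stab} once more, now to $\nu$ and $\mathcal K(x_0)$. Using \eqref{freeze}, we obtain
$$
\Var(\nu)\le c\int\dist^2(\xi,\mathcal K(x_0))\dd\nu\le c\int\psi\dd\nu .
$$
Thus Proposition \ref{env} provides an integrand $F$ satisfying \eqref{F}, with $\{F=0\}=Z$.

\subsubsection*{Step 5: Conclusion} By \eqref{Z}, the map $u$ has zero energy. Since $F\ge0$, it solves \eqref{dp}, and (\emph{i.}) follows. Any other solution $v$ has zero energy as well, so $Dv\in Z$ almost everywhere. As $Z$ is compact, this proves (\emph{ii.}).

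By Lemma \ref{nec}, statement (\emph{iii.}) follows from the fact that
\begin{equation}\label{nomatch}
\mbox{there are no }x_0\in\partial\Omega\mbox{ and }\xi\in Z\mbox{ satisfying \eqref{match}}.
\end{equation}
Indeed, suppose that such a pair exists. Write $\xi=(Dq(x),G(Dd(x),y))$ as in \eqref{Z}, and take $0\ne b\in T_{x_0}\partial\Omega$. The first block of \eqref{match} reads $Dq(x)b=Dq(x_0)b$, so $x=x_0$ by \eqref{qinj}. The second block then reads $G(Dd(x_0),y)b=0$. Since $Dd(x_0)$ is a unit vector orthogonal to $b$, this contradicts Corollary \ref{Gprop} (\emph{iii.}). \qed

\subsection{Proof of Theorem \ref{t2}}
Here we take $N:=N_2$, $d(x):=x_n$ and $u:=x_n\,(f\circ P)$. This map is analytic in $\{x_n>0\}$. By \eqref{Dw} its gradient takes values in $Z:=G(e_n,X)$, so $u$ extends to a Lipschitz map vanishing on $\{x_n=0\}$.

By Corollary \ref{Gprop}, $Z$ is a rigid, compact, analytic submanifold. Let $\psi$ be smooth, equal to $\dist^2(\cdot,Z)$ near $Z$, positive off $Z$, and equal to $|\xi|^2$ outside a ball. Then $\dist^2(\cdot,Z)\le c\psi$, and Lemma \ref{stab} gives \eqref{psirig}. Let $F_0$ be the integrand given by Proposition \ref{env}, and let $\lambda$ be its constant in \eqref{F}.

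It remains to make $F_0$ analytic. Let $h_1,\dots,h_k$ be the functions associated with $Z$ in Lemma \ref{an} (\emph{i.}). We can write
$$
F_0=\sum_{j,l}\alpha_{jl}h_jh_l,\qquad\alpha_{jl}\in C^\infty(\R^{N\times n}).
$$
Near a point of $Z$ this is Taylor's formula, because $F_0$ and $DF_0$ vanish on $Z$ and some of the $h_j$ are coordinates transverse to $Z$. Off $Z$ one takes $\alpha_{jl}=\delta_{jl}F_0/|h|^2$, where $|h|^2:=\sum h_j^2$. A partition of unity gives the global formula.

Since $F_0\ge\eps\psi$, the quotient $|h|^2/F_0$ is bounded on bounded subsets of the complement of $Z$. By Lemma \ref{an} (\emph{ii.}) we can therefore choose analytic functions $\tilde\alpha_{jl}$ so close to $\alpha_{jl}$ that $F:=\sum\tilde\alpha_{jl}h_jh_l$ satisfies
$$
|F-F_0|\le F_0/2,\qquad|D^2(F-F_0)|\le\lambda\qquad\mbox{on }\R^{N\times n}.
$$
Then $F\ge0$ and $\{F=0\}=Z$. Moreover
$$
F-\tfrac\lambda2|\cdot|^2=\left(F_0-\lambda|\cdot|^2\right)+\left(F-F_0+\tfrac\lambda2|\cdot|^2\right)
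$$
is the sum of a polyconvex and a convex function, so $F$ satisfies \eqref{F}. As $F(Du)=0$, the map $u$ is a minimizer on every half ball. By Lemma \ref{nec} with $g=0$ and Corollary \ref{Gprop} (\emph{iii.}), it has no regular boundary point. \qed

\subsection{Proof of Corollary \ref{cor}}
Let $F,Z,u,g$ be as in the proof of Theorem \ref{t1}, and assume without loss of generality that $\lambda\le1$ in \eqref{F}. We regard $\R^N$ as the subspace $\R^N\times\{0\}$ of $\R^L$, and extend $F$ to $\R^{L\times n}$ by adding the squared norm of the last $L-N$ rows. This preserves \eqref{F} and the zero set $Z$.

Fix $R$ so that $(1+|\xi|^2)^{p(x)/2}\le R$ on $\bar\Omega\times Z$. Let $\phi$ be smooth and convex, with $\phi=0$ on $(-\infty,R]$ and $\phi'=1$ on $[R+1,\infty)$. Set
$$
F_*(x,\xi):=F(\xi)+\phi\big((1+|\xi|^2)^{p(x)/2}\big).
$$
For each $x$, the zero set of $F_*(x,\cdot)$ is $Z$. Furthermore, $F_*(x,\cdot)$ is the sum of the polyconvex function $F-\lambda|\cdot|^2$ and of a function whose Hessian is comparable to $(1+|\xi|^2)^{(p(x)-2)/2}\,\mathrm{Id}$, uniformly in $x$.

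After a rigid motion, $\mathcal M$ coincides near the origin with a graph $\{y''=\gamma(y')\}$. Here $y'\in\R^{\dim\mathcal M}$, and $\gamma$ is smooth and compactly supported. For small $r>0$ the diffeomorphism
$$
\Theta(y',y''):=\big(ry',\,ry''+\gamma(ry')\big)
$$
of $\R^L$ maps $u(\bar\Omega)\cup g(\bar\Omega)$ into $\mathcal M$. Both $\Theta$ and $\Theta^{-1}$ have bounded derivatives. Put
$$
\tilde F(x,v,\zeta):=F_*\big(x,D(\Theta^{-1})(v)\,\zeta\big),\qquad\tilde g:=\Theta\circ g .
$$
Polyconvexity is preserved under left multiplication of the argument by a matrix, so \eqref{px} holds with new constants. The admissible map $\Theta\circ u$ has zero energy. Hence every minimizer $v$ satisfies $D(\Theta^{-1}\circ v)\in Z$ almost everywhere, and $\Theta^{-1}\circ v$ is an $\R^N$-valued solution of \eqref{dp}. Definition \ref{dreg} is invariant under diffeomorphisms of the target, so the conclusion follows from Theorem \ref{t1}. \qed

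\section{The Plateau problem}\label{plat}
\subsection{Proof of Theorem \ref{t3}}
Let $F,Z,u$ be as in the proof of Theorem \ref{t1}. In this section $\tau$ denotes a nonzero simple $n$-vector, and $\tau_0:=\langle{\rm d}x_1\wedge\dots\wedge{\rm d}x_n,\tau\rangle$. If $\tau_0\ne0$, there is a unique matrix $\xi(\tau)$ with $\tau=\tau_0\M(\xi(\tau))$.

\subsubsection*{Step 1: The integrand} For $s,t>0$ let
$$
\mathfrak n(s,t):=\frac{s+t}2+\frac{s+t}{10}\,\varpi\left(5\,\frac{s-t}{s+t}\right).
$$
This function is smooth, convex and $1$-homogeneous. It satisfies $\mathfrak n(s,t)\ge\max\{s,t\}$, with equality when $\min\{s,t\}\le\frac23\max\{s,t\}$. By convexity and homogeneity, its gradient $(\alpha,\beta)$ at any point therefore satisfies
\begin{equation}\label{n}
\alpha,\beta\ge0,\qquad\alpha+\beta\ge1,\qquad\mathfrak n(s,t)\ge\alpha s+\beta t\quad\mbox{for all }s,t>0,
\end{equation}
and the last inequality is an equality at that point.

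Let $K:=2\max_Z|\M|$. For a small $\eps>0$ define
$$
\Phi_1(\tau):=|\tau_0|\big(1+\eps F(\xi(\tau))\big),\qquad\Phi_2(\tau):=|\tau|/K,
$$
and
$$
\Phi(\tau):=\begin{cases}
\ \mathfrak n(\Phi_1(\tau),\Phi_2(\tau))&\mbox{if }|\tau_0|>|\tau|/(4K)\\
\ \Phi_2(\tau)&\mbox{if }|\tau_0|\le|\tau|/(2K).
\end{cases}
$$
We require that $\eps F\le1/4$ on the compact set $\{|\M|\le4K\}$. Then $\Phi_1\le\frac58\Phi_2$ on the overlap of the two regions, and the two formulas agree there. So $\Phi$ is smooth, even, positive and $1$-homogeneous, and $\Phi\ge\Phi_2$. For $\xi\in Z$ we have $\Phi_1(\M(\xi))=1$ and $\Phi_2(\M(\xi))\le1/2$. It follows that
\begin{equation}\label{calib}
\Phi(\tau)\ge\tau_0,\quad\mbox{with equality if and only if }\ \tau_0>0\ \mbox{ and }\ \xi(\tau)\in Z .
\end{equation}

\subsubsection*{Step 2: Ellipticity} We claim that, if $\eps$ is small, there is $\lambda'>0$ with the following property. For every simple unit $n$-vector $\bar\tau$ there is a linear form $\omega$ such that
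\begin{equation}\label{supp}
\omega(\bar\tau)=\Phi(\bar\tau),\qquad\Phi(\tau)\ge\omega(\tau)+\lambda'(|\tau|-\bar\tau\cdot\tau)\quad\mbox{for all }\tau .
\end{equation}
This implies ellipticity. Indeed, if $\bar\tau$ orients $D$ and $\partial T=\partial D$, then $T$ and $D$ agree on constant $n$-forms, and it suffices to integrate \eqref{supp} with respect to $\|T\|$.

If $|\bar\tau_0|\le1/(2K)$, then \eqref{supp} holds with $\omega(\tau)=\bar\tau\cdot\tau/K$ and any $\lambda'\le1/K$, because $\Phi\ge\Phi_2$. Since $\Phi$ is even, we may now assume $\bar\tau_0>1/(2K)$. Then $\xi_0:=\xi(\bar\tau)$ lies in the bounded set $\{|\M|<2K\}$. By Lemma \ref{pc} (\emph{ii.}), applied to $F-\lambda|\cdot|^2$, there is a linear form $\ell$ with $|\ell|\le c_4$ and
$$
F(\xi)\ge\ell(\M(\xi))+\lambda|\xi-\xi_0|^2\quad\mbox{for all }\xi,\qquad F(\xi_0)=\ell(\M(\xi_0)).
$$
The constant $c_4$ does not depend on $\bar\tau$ or $\eps$. We fix $\eps$ so that also $\eps c_4\le1/(12K)$. For $\lambda'\le1/(24K)$ put
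$$
\Xi(\tau):=\tau_0+\eps\ell(\tau)+\lambda'(|\tau|-\bar\tau\cdot\tau).
$$

If $\tau_0>|\tau|/(2K)$, then
$$
|\tau|-\bar\tau\cdot\tau=\frac{|\tau|}2\left|\frac\tau{|\tau|}-\bar\tau\right|^2\le c(n,N,K)\,\tau_0\,|\xi(\tau)-\xi_0|^2 .
$$
After reducing $\lambda'$ independently of $\bar\tau$, we thus have $\Xi(\tau)\le\Phi_1(\tau)$, while $\Phi(\tau)=\mathfrak n(\Phi_1(\tau),\Phi_2(\tau))$.

If instead $\tau_0\le|\tau|/(2K)$, then
$$
\Xi(\tau)\le\left(\tfrac12+\tfrac1{12}+\tfrac1{12}\right)|\tau|/K=\tfrac23\Phi_2(\tau),
$$
while $\Phi(\tau)\ge\Phi_2(\tau)=\mathfrak n(\frac23\Phi_2(\tau),\Phi_2(\tau))$.

Let $(\alpha,\beta)$ be the gradient of $\mathfrak n$ at $(\Phi_1(\bar\tau),\Phi_2(\bar\tau))$. In both cases \eqref{n} gives $\Phi(\tau)\ge\alpha\Xi(\tau)+\beta\Phi_2(\tau)$. Since $\alpha\lambda'+\beta/K\ge\lambda'$, this proves \eqref{supp} with
$$
\omega(\tau):=\alpha\big(\tau_0+\eps\ell(\tau)\big)+\beta\,\bar\tau\cdot\tau/K .
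$$

\subsubsection*{Step 3: Minimizing currents} The graph of the Lipschitz map $u$ is an integral current with boundary $\Gamma$. By \eqref{Z} and \eqref{calib}, its energy is $|\Omega|$. For any compactly supported integral current $T$ with the same boundary, \eqref{calib} gives
$$
\Phi(T)\ge T({\rm d}x_1\wedge\dots\wedge{\rm d}x_n)=|\Omega| .
$$
So the minimum is attained. Moreover, if $T$ is any minimizer, then $\|T\|$-almost every tangent plane of $T$ is the graph of a matrix in $Z$.

Suppose that $(x_0,g(x_0))\in\Gamma$ is regular for a minimizer $T$, and let $\Sigma$ be the $C^1$ submanifold in Definition \ref{dell}. Near this point, the tangent planes of $T$ and $\Sigma$ agree $\|T\|$-almost everywhere. As $\Gamma\subset\spt T$ and $Z$ is compact, the tangent plane of $\Sigma$ at $(x_0,g(x_0))$ is the graph of some $\xi\in Z$. This plane contains the tangent space of $\Gamma$, which means that \eqref{match} holds. This contradicts \eqref{nomatch}. \qed

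\end{document}
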